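\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ve}{\varepsilon}
\newcommand{\na}{\nabla}
\title{Global Small-Energy Solutions to the 3D Compressible Navier--Stokes System with Large Oscillations and Vacuum up to a No-Slip Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct global solutions of the barotropic compressible Navier--Stokes equations with the no-slip condition in any smooth bounded domain of $\R^3$, for all physical viscosities and all $\gamma\ge1$. The initial density is bounded, the initial velocity lies in $H^1_0$, and the energy is small. Nothing more is assumed near the boundary, where the density may jump, oscillate and vanish. The solutions satisfy Hoff's estimates and converge exponentially to equilibrium. The velocity is H\"older continuous up to the boundary for positive times, and the density is bounded outside a thin boundary layer. For smooth data with positive density, the solution is smooth outside this layer for all time, and inside it on an open set carrying all the mass. Earlier no-slip results of this type required either a small viscosity ratio or a regular, positive density near the boundary. The main new tool is a one-sided $L^4$ inequality, with an explicit constant, for the harmonic Bergman projection.
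\end{abstract}

\section{Introduction and the main result}

Let $\Omega\subset\R^3$ be a bounded domain with smooth boundary. The density $\rho\ge0$ and the velocity $u$ of a viscous barotropic gas in $\Omega$ satisfy
\begin{equation}\label{NS}
\begin{cases}
\rho_t+\dv(\rho u)=0,\\
(\rho u)_t+\dv(\rho u\otimes u)-\mu\Delta u-\lambda\na\dv u+\na P=0,
\end{cases}
\end{equation}
where
\begin{equation}\label{phys}
P=\rho^\gamma,\qquad \gamma\ge1,\qquad \mu>0,\qquad \lambda\ge\mu/3 .
\end{equation}
The last inequality says that the bulk viscosity is nonnegative. We impose the no-slip condition and prescribe the initial state:
\begin{equation}\label{ibc}
u|_{\partial\Omega}=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0).
\end{equation}

There are three main global theories for \eqref{NS}. Matsumura--Nishida \cite{MN} treated smooth perturbations of a constant state; see Danchin--Tolksdorf \cite{DT} for critical regularity in bounded domains. Lions \cite{Lions} and Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} constructed weak solutions of arbitrary energy for $\gamma>3/2$, about whose regularity little is known. Between these lies the small-energy theory started by Hoff \cite{H95,H02}. It admits discontinuous densities, and yet gives a continuous velocity and particle paths \cite{HS}. Huang--Li--Xin \cite{HLX} developed it into a theory of classical solutions in $\R^3$ with large oscillations and vacuum. Without smallness, smooth solutions can implode \cite{MRRS}.

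The small-energy theory rests on an $L^\infty$ estimate for the effective viscous flux $(\mu+\lambda)\dv u-P$. Slip conditions supply a boundary condition for this flux, and the theory has been extended to them by Hoff \cite{H05} and Cai--Li \cite{CL}; see also \cite{XZ}. The no-slip condition supplies none. The results known in this case carry one of two restrictions.

The first is that $\mu/(\mu+\lambda)$ be sufficiently small. Under this assumption Perepelitsa \cite{P14,P18} obtained Hoff solutions in a half-space and in bounded domains, for positive densities obeying a H\"older condition at the boundary. In two dimensions, Wang--Zhong \cite{WZ1,WZ2} removed these conditions on the density for the half-plane and the disc. They estimate the density in a Lebesgue space with finite exponent, as Bresch--Burtea \cite{BB} had done for anisotropic fluids on the torus. Their theorems, like the earlier one of Huang--Xin--Yan for the disc described in \cite{WZ2}, still need the small ratio, and general domains are left open in \cite{WZ2}.

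The second restriction concerns the data. Fan--Li \cite{FL}, whose paper is our starting point, obtained global classical solutions for all viscosities in \eqref{phys}. They assume that $\rho_0$ is positive near $\partial\Omega$, and their energy threshold depends on the $H^2$ norms of the data there. By interpolation, $\rho_0$ is then uniformly close to a constant near $\partial\Omega$, so large oscillations and vacuum are confined to the interior.

It has thus remained open whether the small-energy theory has a no-slip counterpart under its natural hypotheses: physical viscosities, bounded density, and no further condition at the wall. We prove that it does.

We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$, and
\[
\dot f=f_t+u\cdot\na f,\qquad \sigma(t)=\min\{1,t\},\qquad d(x)=\operatorname{dist}(x,\partial\Omega).
\]
Fix $\bar\rho>0$ and $M\ge\bar\rho+1$, and put $\bar P=\bar\rho^\gamma$. The data are assumed to satisfy
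\begin{equation}\label{data}
0\le\rho_0\le M,\qquad \frac1{|\Omega|}\int_\Omega\rho_0\,dx=\bar\rho,\qquad u_0\in H^1_0(\Omega),\qquad \|\na u_0\|_2\le M .
\end{equation}
The energy is
\[
E=\int_\Omega\Big(\frac12\rho|u|^2+G(\rho)\Big)dx,\qquad G(\rho)=\rho\int_{\bar\rho}^\rho\frac{s^\gamma-\bar P}{s^2}\,ds,
\]
and $C_0$ is its value at $(\rho_0,u_0)$. A \emph{global weak solution} is a pair with $0\le\rho\in C([0,\infty);L^\gamma)$, $u\in L^2(0,\infty;H_0^1)$ and $\rho u$ weakly continuous in $L^2$, which satisfies \eqref{ibc} and solves \eqref{NS} in distributions, the first equation also in the renormalized sense.

\begin{theorem}\label{T1}
Assume \eqref{phys}. There are an absolute constant $p\in(3,4)$ and positive constants $\ve_0,\kappa,C$, depending only on $\mu,\lambda,\gamma,\bar\rho,M,\Omega$, with the following property. If \eqref{data} holds and $C_0\le\ve_0$, then \eqref{NS}--\eqref{ibc} has a global weak solution such that
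\begin{gather}
\sup_{t\ge0}e^{\kappa t}\|P-\bar P\|_p^p+\int_0^\infty e^{\kappa t}\|P-\bar P\|_{p+1}^{p+1}\,dt\le CC_0,\label{T1a}\\
\operatorname*{ess\,sup}_{t>0}e^{\kappa t}\big(\|\na u\|_2^2+\sigma\|\sqrt\rho\dot u\|_2^2\big)+\int_0^\infty e^{\kappa t}\big(\|\sqrt\rho\dot u\|_2^2+\sigma\|\na\dot u\|_2^2\big)dt\le C.\label{T1b}
\end{gather}
With $\delta=CC_0^{1/40}$, it satisfies
\begin{equation}\label{T1c}
P(x,t)\le 2M^\gamma+\frac{\delta}{d(x)}\quad\text{a.e.},\qquad \int_0^\infty\|u\|_\infty\,dt\le\delta .
\end{equation}
The velocity is H\"older continuous on $\overline\Omega\times[\tau,\infty)$ for each $\tau>0$, and for all $t>0$,
\begin{equation}\label{T1d}
E(t)+\int_0^t\big(\mu\|\na u\|_2^2+\lambda\|\dv u\|_2^2\big)ds=C_0 .
\end{equation}
\end{theorem}

The velocity that we construct is log-Lipschitz on compact subsets of $\Omega$, with a constant that is locally integrable on $[0,\infty)$. Hence the particle path $X(s;x,t)$, defined by $\partial_sX=u(X,s)$ and $X(t;x,t)=x$, is unique as long as it stays in $\Omega$. Set
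\[
\cR=\big\{(x,t)\in\Omega\times[0,\infty):\ X(s;x,t)\in\Omega\ \text{ for }0\le s\le t\big\}.
\]
The second theorem says that singularities can originate only at the wall, never leave a layer of width $\delta$, and carry no mass.

\begin{theorem}\label{T2}
The solution constructed for Theorem \ref{T1} has the following properties.

1) The set $\cR$ is relatively open in $\Omega\times[0,\infty)$ and contains $\{d>\delta\}\times[0,\infty)$. For every $t$, one has $\rho(x,t)=0$ for a.e.\ $x$ with $(x,t)\notin\cR$.

2) Suppose in addition that $\rho_0,u_0\in C^\infty(\Omega)$. Then $\rho$ is locally H\"older continuous in $\cR$, and $\rho_t,\na\rho,u_t,\na^2u\in L^2_{\rm loc}(\cR\cap\{t>0\})$. Moreover $(\rho,u)$ is of class $C^\infty$ in the relatively open set
\[
\cO=\{(x,t)\in\cR:\rho(x,t)>0\}=\{(x,t)\in\cR:\rho_0(X(0;x,t))>0\},
\]
which carries the whole mass at every time. In particular, if $\rho_0>0$ in $\Omega$, the solution is $C^\infty$ in $\{d>\delta\}\times[0,\infty)$.
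\end{theorem}

\begin{remark}
The threshold $\ve_0$ involves no lower bound and no modulus of continuity of $\rho_0$. For example, $\rho_0$ may be any measurable function with values in $[0,M]$ on a thin layer along $\partial\Omega$, and constant elsewhere. No compatibility condition is needed. The range $1\le\gamma\le3/2$, which \cite{Lions,FNP} do not reach, is included.
\end{remark}

\begin{remark}
We do not claim uniqueness, a bound for $\rho$ up to the wall, or that $\cR=\Omega\times[0,\infty)$. Under their stronger hypotheses Fan--Li obtain all three. In our setting the flux contains a singular integral of $P$ that is unbounded on $L^\infty$; see \eqref{half}.
\end{remark}

\begin{remark}
On a compact time interval, a strong solution of \eqref{NS} with positive density also solves the approximate system \eqref{AS} below for large $N$. If its data are as in Theorem \ref{T1}, it therefore obeys \eqref{T1a}--\eqref{T1c} throughout its lifespan. Its density can become unbounded only at the wall.
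\end{remark}

The proof has three main ingredients.

\emph{1. A one-sided inequality at the wall.} Let $\cL=\mu\Delta+\lambda\na\dv$, $\nu=\mu+\lambda$, and $S=\dv\cL^{-1}\na$, where $\cL^{-1}$ is the Dirichlet inverse. The pressure contributes $SP$ to $\dv u$. In a half-space,
\begin{equation}\label{half}
\nu S=I-\theta\Pi,\qquad \theta=\frac{\mu}{2\mu+\lambda}\le\frac37,
\end{equation}
where $\Pi$ is the harmonic Bergman projection. Formulas of this type appear in \cite{P14,WZ1,WZ2}, where $\theta\Pi$ is treated as a small perturbation; the Bergman projection was used for steady flows in \cite{PRS}. We observe that only the high part of the pressure needs to be damped, and that this part is nonnegative. We then prove
\[
\int f^3\,\Pi f\le\frac94\int f^4\qquad\text{for all }f\ge0.
\]
Since $\frac94\cdot\frac37<1$, damping prevails in the whole physical range. The inequality is strict, so it survives a small increase of the exponent and the flattening of the boundary.

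\emph{2. Hoff's estimates with an unbounded density.} The first ingredient controls $P$ in $L^\infty_tL^p_x\cap L^{p+1}_{t,x}$, with $p$ slightly above $3$. This is just enough for Hoff's functionals. In the initial layer we use a moving truncation level to show that the high part of the density is $O(t^3)$ in $L^p$, which compensates for the singularity of $\na\dot u$ at $t=0$.

\emph{3. Approximation and interior bounds.} These estimates do not continue strong solutions of \eqref{NS}. We use instead a system in which compression is switched off at very high density. It has long-lived strong solutions, and its density is a subsolution of the continuity equation, which suffices for all upper bounds. A barrier along particle paths then gives the pointwise bound in \eqref{T1c}.

Section \ref{S2} contains the inequality at the wall and the approximate system. Sections \ref{S3}--\ref{S5} give the a priori estimates, and Section \ref{S6} proves the theorems. Local solvability of the approximate system is shown in the Appendix.

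\section{Preliminaries}\label{S2}

Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\mu,\lambda,\gamma,\bar\rho,M,\Omega$ and the Lebesgue exponents involved. We write $z_\pm=\max\{\pm z,0\}$.

\subsection{Some known linear estimates}

The following estimates for the Lam\'e system are in \cite{ADN} and \cite[Section 2]{SWZ}.

\begin{lemma}\label{Lell}
For $1<r<\infty$,
\[
\|\cL^{-1}g\|_{W^{2,r}}\le C\|g\|_r,\qquad \|\cL^{-1}\na g\|_{W^{1,r}}\le C\|g\|_r.
\]
In particular $S$ is bounded on $L^r$. Moreover,
\begin{equation}\label{log}
\|\na\cL^{-1}\na g\|_\infty\le C+C\|g\|_\infty\log(e+\|g\|_{W^{1,6}}).
\end{equation}
\end{lemma}

We also use Bogovskii's operator \cite[Lemma 3.17]{NS}.

\begin{lemma}\label{Lbog}
There is a linear operator $\mathcal B$ on functions of mean zero such that $\dv\mathcal Bf=f$ and $\|\mathcal Bf\|_{W^{1,r}_0}\le C\|f\|_r$ for $1<r<\infty$. If $g\in H^1_0$, then $\|\mathcal B\dv g\|_2\le C\|g\|_2$.
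\end{lemma}

On a relatively open subset of $\Omega\times[0,\infty)$, let $\cH^k$ be the class of functions whose $x$-derivatives of order at most $k$ are H\"older continuous in $(x,t)$ on each compact subset, with an exponent that may depend on that subset. The next lemma is the local $L^r$ and Schauder theory for parabolic systems \cite{Sol}, \cite[Chapter VII]{LSU}. The case $k\ge1$ follows from $k=0$ by difference quotients in $x$.

\begin{lemma}\label{Lpar}
Let $\mathsf B$ be a ball and $J$ a relatively open interval of $[0,\infty)$. On $\mathsf B\times J$, let $0<\rho\in\cH^0$ and let $U\in W^{2,1}_{2,\rm loc}$ solve $U_t-\rho^{-1}\cL U=g$. If $0\in J$, assume $U(\cdot,0)\in C^\infty(\mathsf B)$. Then $g\in L^r_{\rm loc}$, $2\le r<\infty$, implies $U\in W^{2,1}_{r,\rm loc}$, and $\rho,g\in\cH^k$ implies $U\in\cH^{k+2}$.
\end{lemma}

\subsection{An inequality for the harmonic Bergman projection}

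In this subsection functions and norms are taken on $\R^3_+=\{x=(x',x_3):x_3>0\}$. Using the Fourier transform in $x'$, define
\[
\widehat{\Pi f}(\xi,x_3)=\int_0^\infty2|\xi|e^{-|\xi|(x_3+y_3)}\hat f(\xi,y_3)\,dy_3 .
\]
For each $\xi\neq0$ this is the orthogonal projection of $L^2(0,\infty)$ onto $e^{-|\xi|x_3}$. Thus $\Pi$ is an orthogonal projection in $L^2$. Differentiating the Poisson kernel gives its kernel (cf.\ \cite[Chapter 8]{ABR}):
\[
K(x,y)=\frac1\pi\,\frac{2s^2-r^2}{(s^2+r^2)^{5/2}},\qquad s=x_3+y_3,\quad r=|x'-y'|.
\]
Since $2\pi rK=2\,\partial_r\big(r^2(s^2+r^2)^{-3/2}\big)$, and $K>0$ exactly when $r<\sqrt2s$,
\begin{equation}\label{Kplus}
\int_{\R^2}K_+\,dy'=\int_{\R^2}K_-\,dy'=\frac{c_0}{x_3+y_3},\qquad c_0=\frac4{3\sqrt3}.
\end{equation}
By Young's and Hilbert's inequalities, $|K|$ defines a bounded operator on $L^q$ for $1<q<\infty$, with norm locally bounded in $q$. In particular $\Pi^2=\Pi$ on these spaces.

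\begin{lemma}\label{Lkey}
There is an absolute constant $q\in(4,5)$ such that
\begin{equation}\label{key}
\int f^{q-1}\,\Pi f\,dx\le\frac{23}{10}\int f^q\,dx\qquad\text{for all }0\le f\in L^q(\R^3_+).
\end{equation}
For the exponent $4$ the same inequality holds with the constant $9/4$.
\end{lemma}

\begin{proof}
\emph{Step 1. The exponent $4$.} As in the Stroock--Varopoulos inequality \cite{V}, we compare with the quadratic form at $f^2$. Write $a=f(x)$, $b=f(y)$. Since $K$ is symmetric and $\Pi$ has norm one on $L^2$,
\[
\int f^3\Pi f\,dx=\int f^2\,\Pi(f^2)\,dx+\frac12\iint K\,ab(a-b)^2dxdy\le\|f\|_4^4+J,
\]
where
\[
J=\iint_{\{x_3<y_3\}}K_+\,ab(a-b)^2\,dxdy .
\]
For $\frac14<\tau<1$ put $\alpha(\tau)=\beta(\tau)=\frac4{27}$. For $0<\tau\le\frac14$ put
\[
\alpha(\tau)=\frac{\tau(1-\tau)(3-\tau)}4,\qquad \beta(\tau)=\frac{(1-\tau)(1-3\tau)}{4\tau^3},
\]
so that $\alpha+\tau^4\beta=\tau(1-\tau)^2$ in this range. For every $\tau\in(0,1)$ and $a,b\ge0$,
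\begin{equation}\label{ab}
ab(a-b)^2\le\alpha(\tau)a^4+\beta(\tau)b^4 .
\end{equation}
For $\tau>\frac14$ this holds because the left side is at most $\frac4{27}\max\{a,b\}^4$. For $\tau\le\frac14$ it follows from the identity
\[
\alpha a^4+\beta b^4-ab(a-b)^2=(b-\tau a)^2\Big(\frac{\alpha}{\tau^2}a^2+\frac{1-4\tau+\tau^2}{2\tau^2}ab+\beta b^2\Big),
\]
in which the three coefficients of the last factor are positive.

Apply \eqref{ab} with $\tau=(x_3/y_3)^{1/4}$. By \eqref{Kplus}, for fixed $x$ and for fixed $y$ respectively,
\begin{align*}
\int_{\{y_3>x_3\}}K_+\alpha\,dy&=c_0\int_{x_3}^\infty\frac{\alpha\,dy_3}{x_3+y_3}=4c_0\int_0^1\frac{\alpha(\tau)}{1+\tau^4}\frac{d\tau}\tau,\\
\int_{\{x_3<y_3\}}K_+\beta\,dx&=c_0\int_0^{y_3}\frac{\beta\,dx_3}{x_3+y_3}=4c_0\int_0^1\frac{\tau^4\beta(\tau)}{1+\tau^4}\frac{d\tau}\tau .
\end{align*}
Therefore
\[
J\le4c_0\Big(\int_0^{1/4}(1-\tau)^2d\tau+\frac4{27}\log4\Big)\|f\|_4^4=\frac{16}{3\sqrt3}\Big(\frac{37}{192}+\frac4{27}\log4\Big)\|f\|_4^4 .
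\]
The first factor is less than $3.08$ and the bracket is less than $0.4$. Hence $J\le\frac54\|f\|_4^4$.

\emph{Step 2. Exponents near $4$.} Let $g\ge0$ be a simple function with $\|g\|_4=1$, and set
\[
\varphi(z)=\int g^{4-z}\,\Pi(g^z)\,dx,\qquad |z-1|\le\tfrac12 .
\]
This function is analytic. By H\"older's inequality, $|\varphi(z)|$ is at most the norm of $\Pi$ on $L^{4/\operatorname{Re}z}$, which is bounded by an absolute constant. Cauchy's estimate gives $|\varphi(z)-\varphi(1)|\le\frac1{20}$ in a neighbourhood of $1$ that does not depend on $g$. Choose $q\in(4,5)$ with $4/q$ in this neighbourhood. By Step 1, $\varphi(4/q)\le\frac94+\frac1{20}$, which is \eqref{key} for $f=g^{4/q}$. Homogeneity and density finish the proof.
\end{proof}

From now on $q$ is this exponent and $p=q-1\in(3,4)$.

\subsection{Damping in a bounded domain}

\begin{lemma}\label{Lgar}
Under \eqref{phys}, every $0\le f\in L^{p+1}(\Omega)$ satisfies
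\[
\nu\int_\Omega f^p\,Sf\,dx\ge\frac1{100}\|f\|_{p+1}^{p+1}-C\|f\|_2^{p+1}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. The half-space.} After Fourier transformation in $x'$, the Dirichlet Green function of $-\Delta$ in $\R^3_+$ is
\[
\Gamma=\frac1{2|\xi|}\big(e^{-|\xi||x_3-y_3|}-e^{-|\xi|(x_3+y_3)}\big).
\]
So $\dv\Delta^{-1}\na$ has the kernel $(|\xi|^2+\partial_{x_3}\partial_{y_3})\Gamma$, which is the Dirac mass at $x_3=y_3$ minus $|\xi|e^{-|\xi|(x_3+y_3)}$. That is, $\dv\Delta^{-1}\na=I-\frac12\Pi$.

Let $q_*=3q/(q+3)<2$. Suppose that $\tilde v\in W_0^{1,q}(\R^3_+)$ and
\begin{equation}\label{flat}
\cL\tilde v=\na\tilde f+\dv\mathcal G+h,
\end{equation}
where all functions have bounded support. Move $\lambda\na\dv\tilde v$ to the right side and apply $\dv\Delta^{-1}$. This gives
\[
\Big(\nu I-\frac\lambda2\Pi\Big)\dv\tilde v=\Big(I-\frac12\Pi\Big)\tilde f+\dv\Delta^{-1}(\dv\mathcal G+h).
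\]
Since $\Pi^2=\Pi$, the operator on the left has the inverse $\nu^{-1}(I+\frac\lambda{2\mu+\lambda}\Pi)$. Odd reflection and the Calder\'on--Zygmund and Sobolev inequalities now yield
\begin{equation}\label{flat2}
\|\nu\dv\tilde v-(I-\theta\Pi)\tilde f\|_{L^q(\R^3_+)}\le C\big(\|\mathcal G\|_{L^q(\R^3_+)}+\|h\|_{L^{q_*}(\R^3_+)}\big).
\end{equation}

\emph{Step 2. Localization.} Let $\tau\in(0,1)$. Cover $\overline\Omega$ by finitely many balls, each of which either lies compactly in $\Omega$ or, after a rigid motion, meets $\Omega$ in the region above a smooth graph $x_3=\phi(x')$ with $|\na\phi|\le\tau$. Choose smooth $\chi_j\ge0$ supported in these balls with $\sum_j\chi_j^q=1$ on $\overline\Omega$. Let $\chi$ be one of them and $v=\cL^{-1}\na f$. Then
\[
\cL(\chi v)=\na(\chi f)+h,\qquad |h|\le C_\tau(f+|v|+|\na v|).
\]
Lemma \ref{Lell} gives
\[
\|h\|_{q_*}+\|v\cdot\na\chi\|_q\le C_\tau\|f\|_2,\qquad \|\na(\chi v)\|_q\le C\|\chi f\|_q+C_\tau\|f\|_2,
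\]
with $C$ independent of $\tau$.

For a boundary ball, let $\tilde v,\tilde f$ be $\chi v,\chi f$ written in the variables $y=(x',x_3-\phi(x'))$. This change of variables preserves volume, and its coefficients do not depend on $y_3$. Hence \eqref{flat} holds with $|\mathcal G|\le C\tau(|\na\tilde v|+\tilde f)$. Also $|\dv_x(\chi v)-\dv_y\tilde v|\le C\tau|\na\tilde v|$ and $\chi Sf=\dv(\chi v)-v\cdot\na\chi$. From \eqref{flat2} and Lemma \ref{Lkey} we obtain
\begin{equation}\label{loc}
\nu\int_\Omega\chi^qf^pSf\,dx\ge\Big(1-\frac{23}{10}\theta-C\tau\Big)\|\chi f\|_q^q-C_\tau\|\chi f\|_q^p\|f\|_2 .
\end{equation}
For an interior ball, $\nu\dv(\chi v)=\chi f+\dv\Delta^{-1}h$ in $\R^3$, so \eqref{loc} holds as well. Since $\theta\le\frac37$, we have $1-\frac{23}{10}\theta\ge\frac1{70}$. Fix $\tau$ small, use Young's inequality, and sum over $j$.
\end{proof}

\subsection{The approximate system}

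For $N\ge6M$ we consider
\begin{equation}\label{AS}
\begin{cases}
\rho_t+\dv(\rho u)=-\zeta,\qquad \zeta=2(\rho-N)_+(\dv u)_-,\\
\rho\dot u=\cL u-\na P,\qquad u|_{\partial\Omega}=0.
\end{cases}
\end{equation}
Along particle paths the first equation reads
\begin{equation}\label{ode0}
\dot\rho=-\rho\,(\dv u)_++\min\{\rho,2N-\rho\}(\dv u)_- .
\end{equation}
It preserves the interval $0<\rho\le2N$, and there
\begin{equation}\label{sub}
0\le\zeta\le\rho\mathbf 1_{\{\rho>N\}}|\dv u|,\qquad \dot P\le-\gamma P\dv u,\qquad |\dot P|\le\gamma P|\dv u| .
\end{equation}
A \emph{strong solution} on $[0,T]$ is a solution with $0<\inf\rho\le\rho\le2N$ and
\begin{equation}\label{class}
\begin{gathered}
\rho\in L^\infty(0,T;W^{1,6}),\qquad \rho_t\in L^\infty(0,T;L^6),\\
u\in L^\infty(0,T;H^2\cap H^1_0)\cap L^2(0,T;W^{2,6}),\qquad u_t\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0).
\end{gathered}
\end{equation}
For such a solution we abbreviate
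\[
A=\|\na u\|_2,\qquad B=\|\sqrt\rho\dot u\|_2,\qquad D=\|\na\dot u\|_2 .
\]
Both $\dot u$ and $\rho\dot u$ belong to $L^2(0,T;H_0^1)$, and $(\rho\dot u)_t=\cL u_t-\na P_t\in L^2(0,T;H^{-1})$. Thus $A$ and $B$ are continuous in time. The density is continuous on $\overline\Omega\times[0,T]$.

\begin{lemma}\label{Lloc}
Let $\rho_0\in W^{1,6}$, $0<\inf\rho_0\le\rho_0\le2N$ and $u_0\in H^2\cap H_0^1$. Then \eqref{AS} has a strong solution with these data on some time interval. A strong solution on $[0,T^*)$, $T^*<\infty$, extends beyond $T^*$ if $B\in L^\infty(T^*/2,T^*)$ and $D\in L^2(T^*/2,T^*)$.
\end{lemma}

The proof is in the Appendix.

\section{A priori estimates I: Energy estimates}\label{S3}

In Sections \ref{S3}--\ref{S5}, $(\rho,u)$ is a strong solution of \eqref{AS} on $[0,T]$ whose data satisfy \eqref{data}, and
\begin{equation}\label{setup}
E(0)\le\ve<1,\qquad \eta=\ve^{1/5},\qquad N^{-1/2}\log N\le\ve,\qquad T\le\log N .
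\end{equation}
Constants do not depend on $\ve$, $N$, $T$ or $\inf\rho_0$. We decrease $\ve$ finitely many times without comment.

Let $R=3M$ and
\[
\rho^\flat=\min\{\rho,R\},\qquad \rho^\sharp=(\rho-R)_+,\qquad P^\sharp=(P-R^\gamma)_+\ge\rho^\sharp .
\]
Refining the decomposition used in \cite{SWZ,P14,FL}, we write
\[
u=w^\flat+w^\sharp+v,\qquad w^\flat=\cL^{-1}(\rho^\flat\dot u),\quad w^\sharp=\cL^{-1}(\rho^\sharp\dot u),\quad v=\cL^{-1}\na(P-\bar P).
\]
The goal of this section and the next is the following statement.

\begin{lemma}\label{Lboot}
There are $\ve_1>0$ and $\kappa\in(0,\frac14]$ such that, if $\ve\le\ve_1$ and
\begin{equation}\label{H}
A^2+\sigma B^2\le\eta^{-1},\quad \|P^\sharp\|_p\le\eta\sigma^3\quad\text{on }[0,T],\qquad \int_0^Te^{\kappa t}\|P^\sharp\|_4^4\,dt\le1,
\end{equation}
then these three inequalities hold with their right sides halved.
\end{lemma}

We assume \eqref{H} until the end of Section \ref{S5}, and first record some consequences. Since $M\geq\bar\rho+1$, the definition of $G$ gives
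\begin{equation}\label{G}
(\rho^\flat-\bar\rho)^2+(P-M^\gamma)_+\le CG(\rho),\qquad G(\rho)+(\rho-\bar\rho)^2\le C(P-\bar P)(\rho-\bar\rho).
\end{equation}
By \eqref{H}, $\|\rho\|_p+\|P\|_p\le C$. H\"older's inequality gives $\|\rho^\sharp\dot u\|_{2p/(p+1)}\le\|\rho^\sharp\|_p^{1/2}B$, where $2p/(p+1)>3/2$, and $\|\rho^\sharp\dot u\|_2\le C\|\rho^\sharp\|_3D$. By Lemma \ref{Lell} there is an absolute $r_0\in(3,p]$ such that
\begin{equation}\label{w}
\begin{gathered}
\|w^\flat\|_{H^2}\le CB,\qquad \|w^\flat\|_{W^{2,6}}\le CD,\qquad \|\na w^\sharp\|_6\le C\eta D,\\
\|\rho^\sharp\dot u\|_{3/2}+\|w^\sharp\|_{W^{1,r_0}}\le C\eta^{1/2}\sigma^{3/2}B,\qquad \|u\|_{W^{1,r_0}}\le C(1+B).
\end{gathered}
\end{equation}
Since $\rho\le2\rho^\sharp$ where $\rho>N$, it follows that
\begin{equation}\label{zeta}
\|\zeta\|_{3/2}\le C\|\rho^\sharp\|_3\|\na u\|_3\le C\eta\sigma(1+B)\le C\eta^{1/2}.
\end{equation}

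The next lemma adapts the decay argument of \cite{CL,FL}. Its proof uses the last condition in \eqref{H} only without the weight, so it can serve to define $\kappa$.

\begin{lemma}\label{Len}
There is $\kappa\in(0,\frac14]$ such that
\[
\sup_{[0,T]}e^{2\kappa t}E+\int_0^Te^{2\kappa t}A^2\,dt\le C\ve .
\]
\end{lemma}

\begin{proof}
The energy identity for \eqref{AS} is
\begin{equation}\label{en}
E'+\mu A^2+\lambda\|\dv u\|_2^2=-\int_\Omega\zeta\Big(\frac12|u|^2+G'(\rho)\Big)dx\le0,
\end{equation}
because $G'(\rho)\ge0$ for $\rho\ge\bar\rho$. Thus $E\le\ve$ and $\int_0^TA^2dt\le C\ve$. Let $m(t)$ be the mean value of $\rho$. Since $\zeta\le4N^{-1}(P^\sharp)^2|\dv u|$,
\[
0\le\bar\rho-m(t)\le\frac CN\int_0^T\|P^\sharp\|_4^2A\,dt\le\frac CN .
\]

Put $\psi=\mathcal B(\rho-m)$. As $p>3$, Lemma \ref{Lbog} gives
\[
\|\psi\|_\infty+\|\na\psi\|_3\le C,\qquad \|\psi_t\|_2\le C(\|\rho u\|_2+\|\zeta\|_{6/5})\le CA .
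\]
Let $I=\int\rho u\cdot\psi\,dx$ and $Q=\int(P-\bar P)(\rho-\bar\rho)dx$. Testing the momentum equation with $\psi$, we get
\begin{align*}
\int_\Omega P(\rho-m)\,dx-I'&=\int_\Omega\big(\mu\na u:\na\psi+\lambda\dv u\dv\psi-\rho u\cdot\psi_t-\rho u\otimes u:\na\psi+\zeta u\cdot\psi\big)dx\\
&\le CA\|\rho-\bar\rho\|_2+CA^2 .
\end{align*}
The first integral is at least $Q-C/N$. By \eqref{G},
\begin{equation}\label{Q}
\tfrac12Q\le I'+CA^2+C/N,\qquad E\le C(A^2+Q).
\end{equation}
Moreover $\|\rho^\sharp\|_{3/2}^2\le\|\rho^\sharp\|_1\|\rho^\sharp\|_3\le CE$, so
\[
|I|\le\|\rho u\|_{3/2}\|\psi\|_3\le CE^{1/2}\|\rho-\bar\rho\|_{3/2}\le CE .
\]
For a small fixed $c_1>0$, the functional $\mathcal E=E-c_1I$ is therefore comparable to $E$. By \eqref{en} and \eqref{Q} it satisfies $\mathcal E'+2\kappa\mathcal E+\frac\mu2A^2\le C/N$ for some $\kappa\in(0,\frac14]$. Multiply by $e^{2\kappa t}\le N^{1/2}$, integrate, and use \eqref{setup}.
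\end{proof}

Set $H=E+\|P^\sharp\|_4^4$. From \eqref{G} we have $\|P^\sharp\|_1\le CE$. Interpolation, \eqref{H} and Lemma \ref{Len} give
\begin{equation}\label{Hs}
\|P-\bar P\|_r^r\le CH\ \ (2\le r\le4),\qquad \int_0^Te^{\kappa t}H\,dt\le C,\qquad \|P-\bar P\|_2^2\le CE^{1/2}\le C\ve^{1/2}e^{-\kappa t}.
\end{equation}
We now estimate the two functionals introduced by Hoff \cite{H95}.

\begin{lemma}\label{Lhoff}
One has
\[
\sup_{[0,T]}e^{\kappa t}(A^2+\sigma B^2)+\int_0^Te^{\kappa t}(B^2+\sigma D^2)\,dt\le C .
\]
\end{lemma}

\begin{proof}
At each point, either $|\na u|\le2|\na w^\flat|$ or $|\na u|\le2(|\na w^\sharp|+|\na v|)$. Hence, by \eqref{H}, \eqref{w} and \eqref{Hs},
\begin{align}
\|\na u\|_3^3&\le CA^{3/2}\|\na w^\flat\|_6^{3/2}+C\|\na w^\sharp\|_3^3+CH\le CA^{3/2}B^{3/2}+C\eta B^2+CH,\label{u3}\\
\|\na u\|_4^4&\le CA\|\na w^\flat\|_6^3+C\|\na w^\sharp\|_3^2\|\na w^\sharp\|_6^2+CH\le CAB^3+C\eta^2D^2+CH.\label{u4}
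\end{align}

Test the momentum equation with $\dot u\in H^1_0$. The material derivative of $\na u$ differs from $\na\dot u$ by $O(|\na u|^2)$, and $|\dot P|\le\gamma P|\dv u|$. Therefore
\[
\mathcal F=\int_\Omega\Big(\frac\mu2|\na u|^2+\frac\lambda2(\dv u)^2-(P-\bar P)\dv u\Big)dx
\]
satisfies
\[
\mathcal F'+B^2\le C\int_\Omega\big(|\na u|^3+P|\na u|^2\big)dx\le C(\|\na u\|_3^3+A^2+H).
\]
By \eqref{u3} and $A^4\le\eta^{-2}$,
\[
\mathcal F'+\kappa\mathcal F+\tfrac12B^2\le C(\eta^{-2}A^2+H).
\]
We have $\eta^{-2}\ve\le1$, $\mathcal F(0)\le C$, and $\mathcal F\ge\frac\mu4A^2-Ce^{-\kappa t}$ by \eqref{Hs}. Multiplying by $e^{\kappa t}$ and using Lemma \ref{Len}, we find
\begin{equation}\label{h1}
\sup_{[0,T]}e^{\kappa t}A^2+\int_0^Te^{\kappa t}B^2\,dt\le C .
\end{equation}

Next write $\rho\dot u_i=\partial_j\mathbb T_{ij}$ with $\mathbb T_{ij}=\mu\partial_ju_i+(\lambda\dv u-P)\delta_{ij}$. In $L^2(0,T;H^{-1})$,
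\[
(\rho\dot u_i)_t+\dv(\rho\dot u_iu)=\partial_j\big(\dot{\mathbb T}_{ij}+\mathbb T_{ij}\dv u-\mathbb T_{ik}\partial_ku_j\big)=(\cL\dot u)_i+\partial_j\mathcal N_{ij},
\]
where $|\mathcal N|\le C(|\na u|^2+P|\na u|)$. Testing with $\dot u$ gives
\[
\frac12(B^2)'+\mu D^2\le D\|\mathcal N\|_2+\frac12\int_\Omega\zeta|\dot u|^2dx .
\]
The last term is at most $C\eta^{1/2}D^2$ by \eqref{zeta}, and $\|\mathcal N\|_2^2\le C(\|\na u\|_4^4+A^2+H)$. With \eqref{u4} this yields
\[
(B^2)'+\mu D^2\le C(AB)B^2+C(A^2+H).
\]
Multiply by $\sigma e^{\kappa t}$. Since $\int_0^TAB\,dt\le C$, Gr\"onwall's inequality, \eqref{Hs} and \eqref{h1} complete the proof.
\end{proof}

\begin{lemma}\label{Lw}
One has $\displaystyle\int_0^T\|\na w^\flat\|_\infty\,dt\le C\eta^{1/8}$.
\end{lemma}

\begin{proof}
Since $w^\flat=u-v-w^\sharp$,
\[
\int_0^T\|\na w^\flat\|_2^2\,dt\le C\int_0^T\big(A^2+\|P-\bar P\|_2^2+\eta B^2\big)dt\le C\eta .
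\]
The Gagliardo--Nirenberg inequality and \eqref{w} give $\|\na w^\flat\|_\infty\le C\|\na w^\flat\|_2^{1/4}D^{3/4}$. The integral in question is thus at most
\[
C\Big(\int_0^T\|\na w^\flat\|_2^2dt\Big)^{1/8}\Big(\int_0^T\sigma e^{\kappa t}D^2dt\Big)^{3/8}\Big(\int_0^\infty(\sigma e^{\kappa t})^{-3/4}dt\Big)^{1/2}\le C\eta^{1/8}.\qedhere
\]
\end{proof}

\section{A priori estimates II: The pressure up to the boundary}\label{S4}

\subsection{The high part of the pressure}

\begin{lemma}\label{LP}
One has $\|P^\sharp\|_p\le C\ve^{1/p}\sigma^3$ on $[0,T]$, and
\begin{equation}\label{Pp}
\sup_{[0,T]}e^{\kappa t}\|P-\bar P\|_p^p+\int_0^Te^{\kappa t}\|P-\bar P\|_{p+1}^{p+1}\,dt\le C\ve .
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1. A moving level.} Let $a(t)=\|\dv w^\flat\|_\infty$ and $k(t)=\frac18t^{-1/2}\mathbf 1_{\{t<1\}}$. Define
\[
\Theta(t)=M^\gamma\exp\int_0^t(\gamma a+k)\,ds,\qquad f=(P-\Theta)_+,\qquad Y=\|f\|_p .
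\]
By Lemma \ref{Lw}, $M^\gamma\le\Theta\le2M^\gamma\le R^\gamma-1$. Consequently
\begin{equation}\label{f}
Y(0)=0,\qquad Y\le C,\qquad \|f\|_1\le CE,\qquad P^\sharp\le f,\qquad |\{\rho>R\}|\le Y^p .
\end{equation}
Since $P=f+\min\{P,\Theta\}$, we can write
\[
\dv u=Sf+\dv w^\flat+\dv w^\sharp+g,\qquad g=S(\min\{P,\Theta\}-\bar P).
\]
The function to which $S$ is applied in $g$ is bounded by $C|\rho^\flat-\bar\rho|$. Thus
\begin{equation}\label{g}
\|g\|_r^r\le C_rE\qquad(2\le r<\infty).
\end{equation}

\emph{Step 2. The differential inequality.} By \eqref{sub},
\begin{equation}\label{Yp}
(Y^p)'\le-\int_\Omega\big((p\gamma-1)f^p+p\gamma\Theta f^{p-1}\big)\dv u\,dx-p\Theta(\gamma a+k)\int_\Omega f^{p-1}dx .
\end{equation}
We insert the four parts of $\dv u$. By Lemma \ref{Lgar}, the boundedness of $S$ on $L^p$ and $Y\le C$, the contribution of $Sf$ is at most $-3c\|f\|_{p+1}^{p+1}+CY^p$ for some $c>0$. The contribution of $\dv w^\flat$ is at most
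\[
CaY^p+p\gamma\Theta a\int_\Omega f^{p-1}dx,
\]
and the second term cancels against the last term of \eqref{Yp}. By Young's inequality, the two remaining parts contribute at most
\[
c\|f\|_{p+1}^{p+1}+CY^{p-1}\big(\|\na w^\sharp\|_p+\|\na w^\sharp\|_{2p}^2\big)+C\int_\Omega f^{p-1}(|g|+g^2)\,dx .
\]
Put $Z=\|\rho^\sharp\|_p$, so that $Z\le\min\{Y,\sigma\}$. Since $p>3$, Lemma \ref{Lell}, Sobolev's inequality and \eqref{f} give
\begin{align*}
\|\na w^\sharp\|_{2p}^2&\le C\|\rho^\sharp\dot u\|_{6p/(p+6)}^2\le CZ^2D^2\le C\sigma D^2Y,\\
\|\na w^\sharp\|_p&\le C\|\rho^\sharp\dot u\|_{3p/(p+3)}\le CZ|\{\rho>R\}|^{1/6}D\le CZY^{1/2}D\le C\sigma^{1/2}DY .
\end{align*}
Let $b=a+\sigma D^2$. Then $\int_0^Tb\,dt\le C$, and we have shown that
\begin{equation}\label{main}
(Y^p)'+2c\|f\|_{p+1}^{p+1}\le C(1+b)Y^p+\int_\Omega f^{p-1}\big(C(|g|+g^2)-k\big)_+dx .
\end{equation}

\emph{Step 3. Integration.} For $t<1$ use $(z-k)_+\le z^5k^{-4}=Ct^2z^5$, valid for $z\geq0$. By \eqref{g}, the last term of \eqref{main} is at most $Ct^2\ve^{1/p}Y^{p-1}$. Gr\"onwall's inequality gives
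\begin{equation}\label{Yshort}
Y(t)\le C\ve^{1/p}t^3\qquad(t\le1).
\end{equation}
For every $t$, that term is also at most $CY^p+CE$. For any $\tau>0$ we have $Y^p\le\tau\|f\|_{p+1}^{p+1}+C_\tau\|f\|_1$. Hence \eqref{main}, \eqref{f} and Lemma \ref{Len} imply
\[
(e^{\kappa t}Y^p)'+ce^{\kappa t}\|f\|_{p+1}^{p+1}\le Cb\,e^{\kappa t}Y^p+C\ve e^{-\kappa t}.
\]
It follows that $\sup e^{\kappa t}Y^p+\int_0^Te^{\kappa t}\|f\|_{p+1}^{p+1}dt\le C\ve$. Together with \eqref{Yshort}, $P^\sharp\le f$ and $|P-\bar P|\le f+C|\rho^\flat-\bar\rho|$, this proves the lemma.
\end{proof}

\subsection{Proof of Lemma \ref{Lboot}}

Lemma \ref{Lhoff} gives $A^2+\sigma B^2\le C$. Lemma \ref{LP} gives $\|P^\sharp\|_p\le C\ve^{1/4}\sigma^3$ and
\[
\int_0^Te^{\kappa t}\|P^\sharp\|_4^4\,dt\le\int_0^Te^{\kappa t}\big(\|P^\sharp\|_1+\|P^\sharp\|_{p+1}^{p+1}\big)dt\le C\ve .
\]
Since $\eta=\ve^{1/5}$, each bound is less than half of the corresponding one in \eqref{H} when $\ve$ is small.\qed

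\section{A priori estimates III: Pointwise and interior estimates}\label{S5}

Let $F=\nu\dv u-(P-\bar P)$ be the effective viscous flux.

\begin{lemma}\label{Lpt}
One has
\[
P(x,t)\le2M^\gamma+\frac{C\eta^{1/2}}{d(x)}\quad\text{on }\Omega\times[0,T],\qquad \int_0^T\|u\|_\infty\,dt\le C\eta^{1/8}.
\]
\end{lemma}

\begin{proof}
The second bound follows from
$\|u\|_\infty\le C(\|\na w^\flat\|_\infty+\eta^{1/2}B+\|P-\bar P\|_p)$
and Lemmas \ref{Lhoff}, \ref{Lw} and \ref{LP}.

For the first, put $F^\sharp=F-\nu\dv w^\flat$, so that $\Delta F^\sharp=\dv(\rho^\sharp\dot u)$. By \eqref{w}, Lemma \ref{Lhoff} and \eqref{Pp},
\[
\|F^\sharp\|_3+\|w^\sharp+v\|_\infty\le C\eta^{1/2},\qquad j:=\|\rho^\sharp\dot u\|_{3/2}\le C\eta^{1/2}\sigma .
\]
Let $W(x)=M^\gamma+L\eta^{1/2}/d(x)$, with $L$ to be chosen. The constants below do not depend on $L$. The function $\sup_xP/W$ is continuous in $t$ and is at most $1$ initially. So it suffices to show that $P\le3W$ on $\Omega\times[0,T']$ implies $P\le2W$ there.

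Fix $x$, and let $\mathsf B$ be the ball with centre $x$ and radius $d(x)/2$. Then $\rho^\sharp\le6W(x)$ in $\mathsf B$. Put $h=\mathbf 1_{\mathsf B}\rho^\sharp\dot u$ and $F_1=\dv\Delta^{-1}h$, where $\Delta^{-1}$ now denotes the Newtonian potential. Then $\|F_1\|_{L^3(\R^3)}\le Cj$. Splitting the integral at distance $r$ from $x$, we also get
\[
|F_1(x)|\le C\inf_{r>0}\big(r^{1/2}\|h\|_6+r^{-1}\|h\|_{3/2}\big)\le Cj^{1/3}(W(x)D)^{2/3}.
\]
The function $F^\sharp-F_1$ is harmonic in $\mathsf B$, so its value at $x$ is bounded by $C\eta^{1/2}/d(x)$. Since $|w^\flat|\le d\|\na w^\flat\|_\infty$, we conclude that
\[
|F|+\frac{|u|}d\le C\|\na w^\flat\|_\infty+\frac{C\eta^{1/2}}d+Cj^{1/3}(WD)^{2/3}.
\]
Where $P\ge W$ we have $P-\bar P\ge(1-\bar PM^{-\gamma})W$. Along a particle path, at almost every time at which $P\geq W$, \eqref{sub} therefore gives
\begin{align*}
\frac d{dt}\log\frac PW&\le-\frac\gamma\nu(P-\bar P+F)+\frac{|u|}d\\
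&\le-2cW+\frac{C\eta^{1/2}}d+Cj^{1/3}(WD)^{2/3}+C\|\na w^\flat\|_\infty\le CjD^2+C\|\na w^\flat\|_\infty .
\end{align*}
In the last step we fixed $L$ with $cL\ge C$ and used Young's inequality. The right side has time integral at most $C\eta^{1/2}+C\eta^{1/8}\le\log2$. Hence $P\le2W$.
\end{proof}

Let $\mathsf B'\Subset\mathsf B\Subset\Omega$ be balls, and let $\chi\in C_c^\infty(\mathsf B)$ equal $1$ on $\mathsf B'$. We use a local form of the effective velocity of Hoff \cite{H02} and Haspot \cite{Ha}:
\begin{equation}\label{UV}
V=\nu^{-1}\na\Delta^{-1}(\chi P),\quad U=u-V;\qquad \cL U=\rho\dot u,\quad F=\nu\dv U+\bar P\quad\text{in }\mathsf B'.
\end{equation}

\begin{lemma}\label{Lint}
For every open $\Omega'\Subset\Omega$ and every $T_0<\infty$, the quantity
\[
\|F\|_{W^{1,4}(\Omega')}+\sup_{x,y\in\Omega'}\frac{|u(x,t)-u(y,t)|}{|x-y|\log(e+|x-y|^{-1})}
\]
is bounded in $L^{9/8}(0,\min\{T,T_0\})$, and $F$ is bounded in $L^2(0,\min\{T,T_0\};H^1(\Omega'))$, independently of $N$.
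\end{lemma}

\begin{proof}
By Lemma \ref{Lpt}, $\rho$ is bounded on $\mathsf B$. So $V$ is bounded and log-Lipschitz, uniformly in time, and
\[
\|\rho\dot u\|_{L^2(\mathsf B)}\le C_{\mathsf B}B,\qquad \|\rho\dot u\|_{L^4(\mathsf B)}\le C_{\mathsf B}B^{1/4}D^{3/4}.
\]
Interior elliptic estimates bound $U$ in $H^2_{\rm loc}(\mathsf B')$ by a multiple of $1+B$, and in $W^{2,4}_{\rm loc}(\mathsf B')$ by a multiple of $1+B^{1/4}D^{3/4}$. Finally,
\[
\int(B^{1/4}D^{3/4})^{9/8}dt\le\Big(\int B^2dt\Big)^{9/64}\Big(\int\sigma D^2dt\Big)^{27/64}\Big(\int_0^{T_0}\sigma^{-27/28}dt\Big)^{7/16},
\]
which is bounded by Lemma \ref{Lhoff}. A finite covering of $\overline{\Omega'}$ ends the proof.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{S6}

\begin{proof}[Proof of Theorem \ref{T1}]
If $C_0=0$, take $(\rho,u)=(\bar\rho,0)$. Otherwise let $\ve=2C_0$, with $\ve_0$ so small that all the preceding lemmas apply.

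\emph{Step 1. Approximate solutions.} Extend $\rho_0$ by zero, mollify at scale $1/N$, and multiply by $1-1/N$. Then form the convex combination with the constant $M$ that has mean $\bar\rho$ on $\Omega$. This gives strictly positive functions $\rho_0^N\in C^\infty(\overline\Omega)$, bounded by $M$. They converge to $\rho_0$ in $L^1$, and locally uniformly if $\rho_0$ is continuous in $\Omega$. Choose $u_0^N\in C_c^\infty(\Omega)$ with $\|\na u_0^N\|_2\le M$ and $u_0^N\to u_0$ in $H^1$. For large $N$ these data satisfy \eqref{data} and have energy at most $\ve$, and $N^{-1/2}\log N\le\ve$.

Let $(\rho^N,u^N)$ be a strong solution of \eqref{AS} with these data that cannot be extended. Since $\rho^N<R$ for a short time, \eqref{H} holds initially. By Lemma \ref{Lboot} and continuity, it holds as long as the solution exists and $t\le\log N$. Lemmas \ref{Lhoff} and \ref{Lloc} then show that the solution exists on $[0,\log N]$, where it satisfies all the estimates above.

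\emph{Step 2. Convergence of the velocity.} By \eqref{w} and Lemma \ref{Lhoff}, $\|u^N\|_{W^{1,r_0}}\le C\sigma^{-1/2}$. So $u^N_t=\dot u^N-u^N\cdot\na u^N$ is bounded in $L^2(\tau,\log N;L^2)$ for each $\tau>0$. Interpolation between $W^{1,r_0}$ and $L^2$ shows that the $u^N$ are uniformly H\"older continuous on $\overline\Omega\times[\tau,\log N]$. Along a subsequence, for all $0<\tau<T<\infty$,
\begin{equation}\label{conv}
u^N\to u\quad\text{in }C(\overline\Omega\times[\tau,T])\cap L^1(0,T;C(\overline\Omega))\cap L^2(0,T;L^6).
\end{equation}
In addition $\na u^N\rightharpoonup\na u$ in $L^2(0,T;L^2)$ and $\dot u^N\rightharpoonup\dot u$ in $L^2(\tau,T;H_0^1)$.

\emph{Step 3. Convergence of the density.} By \eqref{sub},
\begin{equation}\label{zto0}
\|\zeta^N\|_{6/5}\le C\|\rho^N\mathbf 1_{\{\rho^N>N\}}\|_3\le CN^{1-p/3}\to0
\end{equation}
uniformly in time. Thus $\rho^N_t$ is bounded in $L^\infty(0,T;H^{-1})$, and we may assume that $\rho^N\to\rho$ in $C([0,T];L^p_{\rm weak})\cap C([0,T];H^{-1})$. The limit, extended by zero, solves the continuity equation in $\R^3$. Since $\rho\in L^\infty(0,T;L^3)$, it is a renormalized solution and belongs to $C([0,T];L^1)$ \cite{DL,Lions}. By interpolation it belongs to $C([0,T];L^r)$ for $r<p\gamma$.

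We now use the argument of Lions \cite{Lions}, writing $\langle\cdot\rangle$ for weak limits. By Lemma \ref{Lint}, $F^N$ is bounded in $L^2(0,T;H^1_{\rm loc})$, so $\langle\rho F\rangle=\rho\langle F\rangle$. Since $P$ is increasing, this gives
\[
\nu\big(\langle\rho\dv u\rangle-\rho\dv u\big)=\langle\rho P\rangle-\rho\langle P\rangle\ge0 .
\]
Here $\rho^N\dv u^N$ and $\rho^NP^N$ are bounded in $L^\infty(0,T;L^{6/5})$. As $\zeta^N(1+\log\rho^N)\ge0$,
\[
\int_\Omega\rho^N\log\rho^N(t)\,dx\le\int_\Omega\rho_0^N\log\rho_0^N\,dx-\int_0^t\!\!\int_\Omega\rho^N\dv u^N\,dxds .
\]
The limit satisfies the same relation with equality. Hence
$\limsup_N\int\rho^N\log\rho^N(t)\,dx\le\int\rho\log\rho(t)\,dx$.
By strict convexity, $\rho^N(t)\to\rho(t)$ in $L^1$ for every $t$, and therefore in $L^r$ for $r<p\gamma$.

\emph{Step 4. The limit.} By \eqref{conv}, \eqref{zto0} and Step 3 we can pass to the limit in
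\[
(\rho^Nu^N)_t+\dv(\rho^Nu^N\otimes u^N)+\zeta^Nu^N=\rho^N\dot u^N=\cL u^N-\na P^N,
\]
including the initial condition. So $(\rho,u)$ is a global weak solution and $\rho\dot u=\cL u-\na P$. Lower semicontinuity and Lemmas \ref{Lhoff}, \ref{LP} and \ref{Lpt} give \eqref{T1a}--\eqref{T1c}, because $\eta^{1/8}=(2C_0)^{1/40}$.

On $\Omega\times(\tau,t)$ the velocity is bounded and of class $H^1$, and $\rho,P\in L^3$. We may thus test the continuity equation with $|u|^2/2$, renormalize it with $G$, and test the momentum equation with $u$. This gives the energy equality between $\tau$ and $t$. By \eqref{en}, $E(\tau)\le C_0$. Conversely, $\rho|u|^2\ge2\rho u\cdot u_0-\rho|u_0|^2$, so the continuity of $\rho$ and the weak continuity of $\rho u$ give $\liminf_{\tau\to0}E(\tau)\ge C_0$. This proves \eqref{T1d}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1. The set $\cR$.} The bounds of Lemma \ref{Lint} pass to the limit. By Osgood's criterion, particle paths are unique while they stay in $\Omega$. The integral curves of $u$ and $u^N$ in $\overline\Omega$ are equicontinuous, since these fields are bounded by $C\sigma^{-1/2}$. Any limit of integral curves of $u$ is again one. Hence a limit point of the complement of $\cR$ lies on an integral curve that has met the wall, and $\cR$ is relatively open. By \eqref{T1c} each path has length at most $\delta$, so $\cR\supset\{d>\delta\}\times[0,\infty)$.

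Let $X^N$ denote the paths of $u^N$. By \eqref{conv}, their limits are integral curves of $u$. Thus $X^N(\cdot\,;x,t)\to X(\cdot\,;x,t)$ uniformly on $[0,t]$ if $(x,t)\in\cR$, whereas $\min_{s\le t}d(X^N(s;x,t))\to0$ if $(x,t)\notin\cR$. In the second case,
\[
\ell^N(x):=\int_0^t\frac{|u^N|}{d}\big(X^N(s;x,t),s\big)\,ds\ge\log\frac{d(x)}{\min_{s\le t}d(X^N(s;x,t))}\to\infty .
\]
We average this quantity, in the spirit of \cite{Ai}. Since $\zeta^N\ge0$, the product of $\rho^N$ and the Jacobian of the flow does not increase along paths. Hardy's inequality gives
\[
\int_\Omega\rho^N(t)\,\ell^N\,dx\le\int_0^t\!\!\int_\Omega\rho^N\frac{|u^N|}d\,dxds\le C\int_0^t\|\na u^N\|_2\,ds\le C .
\]
Let $\Sigma=\{x\in\Omega:(x,t)\notin\cR\}$. For any $L>0$,
\[
\int_\Sigma\rho^N(t)\,dx\le\frac CL+C\,|\Sigma\cap\{\ell^N<L\}|^{1/2}.
\]
Letting $N\to\infty$ and then $L\to\infty$ proves part 1).

\emph{Step 2. The density along paths.} Now let the data be smooth in $\Omega$, and let $(x,t)\in\cR$. For large $N$ the paths $X^N(\cdot\,;x,t)$ stay in a fixed compact subset of $\Omega$, where $\rho^N$ is bounded by Lemma \ref{Lpt} and $\zeta^N=0$. So $r^N(s)=\rho^N(X^N(s),s)$ satisfies
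\[
\nu\frac{dr^N}{ds}=-r^N\big((r^N)^\gamma-\bar P+F^N(X^N(s),s)\big).
\]
By Lemma \ref{Lint} and $W^{1,4}\subset C^{1/4}$, the functions $F^N(X^N(s),s)$ converge weakly in $L^{9/8}(0,t)$ to $F(X(s),s)$, and the $r^N$ are equicontinuous. They therefore converge uniformly to the unique solution of
\begin{equation}\label{ode}
\nu\frac{dr}{ds}=-r\big(r^\gamma-\bar P+F(X(s;x,t),s)\big),\qquad r(0)=\rho_0(X(0;x,t)).
\end{equation}
We may thus take $\rho(x,t)=r(t)$ on $\cR$. In particular the two descriptions of $\cO$ agree.

The flow of a log-Lipschitz field is H\"older continuous. Also, $F$ is locally in $L^{9/8}_tC^{1/4}_x$. Gr\"onwall's inequality in \eqref{ode} shows that $\rho$ is locally H\"older continuous in $x$, and \eqref{ode} itself shows that it is H\"older continuous along paths. Since the paths are H\"older continuous in time, $\rho\in\cH^0$ on $\cR$.

Apply \eqref{UV} on cylinders $\mathsf B\times J$ with compact closure in $\cR$. Then $V\in\cH^1$, and $U$ is locally in $L^{9/8}_tW^{2,4}_x$. Hence $u$ is locally in $L^1_tC^1_x$, and the flow is locally bi-Lipschitz in $\cR$. The forcing in \eqref{ode} is then locally in $L^1_tW^{1,4}$ as a function of the initial position. Difference quotients show that $\na\rho$ is locally in $L^\infty_tL^4_x$. The equations give $\rho_t,\na^2u\in L^2_{\rm loc}(\cR)$, and $u_t\in L^2_{\rm loc}$ for $t>0$ is already known.

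\emph{Step 3. Smoothness in $\cO$.} Take the cylinder with compact closure in $\cO$. On $\mathsf B'\times J$,
\begin{equation}\label{Ueq}
U_t-\rho^{-1}\cL U=-u\cdot\na u-V_t,
\end{equation}
where, by the renormalized continuity equation,
\begin{equation}\label{Vt}
\nu V_t=\na\Delta^{-1}\big(-\dv(\chi Pu)+Pu\cdot\na\chi-(\gamma-1)\chi P\dv u\big).
\end{equation}
Thus $V_t\in L^\infty_tL^6_x$. On the cylinder $\rho$ is bounded below, so $\dot u\in L^2$. Moreover $u\cdot\na u\in L^2$, because $u\in L^2_tL^\infty_x$ by \eqref{w}. Hence $U\in W^{2,1}_{2,\rm loc}$. If $0\in J$, then $U(\cdot,0)=u_0-V(\cdot,0)$ is smooth, since $\rho_0>0$ on $\overline{\mathsf B}$.

The functions $V$ and $\na V$ are bounded. The parabolic Sobolev embeddings and Lemma \ref{Lpar} show, successively for $r=\frac52$, $4$ and $6$, that $u\cdot\na u\in L^r_{\rm loc}$ and $U\in W^{2,1}_{r,\rm loc}$. As $6>5$, it follows that $u\in\cH^1$ on $\cO$.

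Suppose that $\rho\in\cH^k$ and $u\in\cH^{k+1}$ on $\cO$. Then the right side of \eqref{Ueq} is in $\cH^k$, by \eqref{Vt} and the Schauder estimate for the Newtonian potential. Lemma \ref{Lpar} gives $U\in\cH^{k+2}$, so $F\in\cH^{k+1}$ throughout $\cO$. This set contains the backward path of each of its points. Differentiating the flow and \eqref{ode} with respect to $x$ therefore gives $\rho\in\cH^{k+1}$. Then $V\in\cH^{k+2}$ and $u\in\cH^{k+2}$. By induction, all $x$-derivatives of $\rho$ and $u$ are continuous in $\cO$. Time derivatives follow from \eqref{NS}, since $\rho>0$ there.
\end{proof}

\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}\setcounter{equation}{0}

We prove Lemma \ref{Lloc} by the usual linearization, as in \cite{CCK}. Constants may now depend on $N$.

\emph{Step 1. Local existence.} Let $\mathcal X$ be the set of fields $u$ with $u(0)=u_0$ for which the four norms in the second line of \eqref{class} are at most $\Lambda$. It is convex, compact in $C([0,T];H^1)$, and nonempty for large $\Lambda$. Given $u\in\mathcal X$, solve \eqref{ode0} along its paths. The right side of \eqref{ode0} is locally Lipschitz in $\rho$ and $\dv u$. Hence $0<\rho\le2N$, $|\dot\rho|\le\rho|\dv u|$, and
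\begin{equation}\label{A1}
\frac d{dt}\|\na\rho\|_6\le C\|\na u\|_\infty\|\na\rho\|_6+C\|\na^2u\|_6 .
\end{equation}
Below, $C_1$ denotes constants that depend on the data but not on $\Lambda$. We have $\int_0^T\|u\|_{W^{2,6}}dt\le T^{1/2}\Lambda$ and $\|u(t)-u_0\|_{W^{1,3}}\le CT^{1/4}\Lambda$. Put $g=-\rho u\cdot\na u-\na P$. If $T$ is small in terms of $\Lambda$, then for almost every $t$,
\[
\|\rho\|_{W^{1,6}}+\|1/\rho\|_\infty+\|g\|_2\le C_1,\qquad \|\rho_t\|_6+\|g\|_6+\|g_t\|_{H^{-1}}\le C(\Lambda).
\]
In the last bound the term $\rho u\cdot\na u_t$ is integrated by parts.

Solve the linear problem $\rho\tilde u_t-\cL\tilde u=g$, $\tilde u|_{\partial\Omega}=0$, $\tilde u(0)=u_0$, by Galerkin's method in the eigenfunctions of $\cL$. Then $\|\tilde u_t(0)\|_2\le C_1$. Differentiating in time and testing with $\tilde u_t$ gives
\[
\frac d{dt}\|\sqrt\rho\,\tilde u_t\|_2^2+\mu\|\na\tilde u_t\|_2^2\le C(\Lambda)\big(1+\|\sqrt\rho\,\tilde u_t\|_2^2\big).
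\]
With Lemma \ref{Lell}, this bounds the four norms of $\tilde u$ by $C_1$ when $T$ is small. Choosing first $\Lambda$ and then $T$, we obtain a map $u\mapsto\tilde u$ of $\mathcal X$ into itself.

If $u_n\to u$ in $\mathcal X$, then $u_n\to u$ in $L^1(0,T;W^{1,\infty})$ by interpolation, and the densities converge uniformly. Uniqueness for the linear problem gives $\tilde u_n\to\tilde u$. Schauder's theorem provides a fixed point, which is a strong solution.

\emph{Step 2. Continuation.} Let $y=e+\|\na\rho\|_6$. Since $\rho\le2N$, Lemma \ref{Lell} applied to $u=\cL^{-1}(\rho\dot u)+\cL^{-1}\na P$ gives
\[
\|u\|_{H^2}\le C(B+y),\qquad \|u\|_{W^{2,6}}\le C(D+y),\qquad \|\na u\|_\infty\le C(D+\log y).
\]
By \eqref{A1}, $y'\le C(1+D)\,y\log y$. So $y$ is bounded on $(T^*/2,T^*)$. It follows that $\na u\in L^1(0,T^*;L^\infty)$, that $\rho$ stays bounded below, and that \eqref{class} holds on $[0,T^*]$. Step 1, applied at time $T^*$, extends the solution.\qed

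\end{document}
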